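\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\be}{\mathbf e}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}

\title[Rank one flows with prescribed spectrum]
{On flat trigonometric sums and rank one flows with prescribed spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Prikhod'ko gave a construction of rank one flows with simple Lebesgue spectrum. We determine all possible discrete and absolutely continuous parts of the spectrum of a rank one flow. For every countable group $\Lambda\subset\R$ and every symmetric $\Lambda$-invariant set $E$, there is a rank one flow with eigenvalue group $\Lambda$ whose absolutely continuous spectral type is Lebesgue measure on $E$. Moreover, a measure without singular continuous part is the spectral type of a rank one flow as soon as it is the spectral type of some free ergodic flow. The same holds for transformations. We also show that every non-compact locally compact second countable abelian group has a probability preserving rank one action with simple Haar spectrum.
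\end{abstract}

\maketitle

\section{Introduction}

A measure preserving flow has \emph{rank one} if the levels of a single sequence of Rokhlin towers approximate all measurable sets. Its spectrum is then simple, and so is described by one measure class on the line. The main theorem of Prikhod'ko's paper \cite{P1} states that this class can be the Lebesgue one. Here we find all classes without singular continuous part that occur, and we extend the Lebesgue case to all non-compact locally compact second countable abelian groups. The analytic tool is a family of words whose Fourier transform is, up to a phase, again a word in the same alphabet.

\subsection{Spectral invariants and their constraints}

Let $G$ be a non-compact locally compact second countable abelian group. Haar measure and cardinality are both denoted by $|\cdot|$. We put $\hat f(\xi)=\int f(x)\xi(x)\,dx$ and give $\hat G$ the Plancherel measure. The norm of $L^2(W)$ is written $\|\cdot\|_W$. For $G=\R$ or $\Z$ we have $\hat G=\R$ or $\T=\R/\Z$, and $\xi(x)=e(\xi x)$ with $e(t)=e^{2\pi it}$.

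For an action $T$ of $G$ preserving a standard probability space $(X,\mu)$, put $\hat T^tf=f\circ T^{-t}$ and define $\sigma_f$ by $\langle\hat T^tf,f\rangle=\int\xi(t)\,d\sigma_f(\xi)$. The \emph{spectral type} $\sigma$ is the maximal class among the $\sigma_f$, constants included. If $T$ is ergodic, the atoms of $\sigma$ form the countable group $\Lambda$ of eigenvalues. The absolutely continuous part of $\sigma$ is equivalent to Haar measure on a set $E$. Complex conjugation and multiplication by eigenfunctions show that, up to null sets,
\begin{equation}\label{sym}
-E=E,\qquad E+\la=E\quad(\la\in\Lambda).
\end{equation}
For a free action of $\R$ or $\Z$, Rokhlin's lemma gives approximate eigenfunctions of every frequency, so $\sigma$ has full support. If there is no singular continuous part, this means that
\begin{equation}\label{full}
W\cap\Lambda\ne\varnothing\ \text{ or }\ |W\cap E|>0\quad\text{for every non-empty open }W\subset\hat G.
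\end{equation}

Banach's problem asks for simple spectrum of type $\delta_0+{}$Lebesgue; for general groups see Kirillov \cite{Ki}. Mathew and Nadkarni \cite{MN} found a Lebesgue component of multiplicity two, and Guenais \cite{Gu} a simple Haar component for certain torsion groups. A recent preprint of OpenAI \cite{O1} solves the problem for $\Z$ by a smooth diffeomorphism of $\T^3$.

\subsection{Rank one actions}

\begin{defn}
A \emph{shape} is a relatively compact Borel set $F\subset G$ with non-empty interior. A \emph{step} from $F$ to a shape $F'$ is a non-empty finite set $C$ such that the sets $F+c$, $c\in C$, are disjoint and lie in $F'$. Its \emph{loss} is $\log\bigl(|F'|/(|C||F|)\bigr)$. We put
\[
V_Cf=|C|^{-1/2}\sum_{c\in C}f(\cdot-c),\qquad P_C(\xi)=|C|^{-1/2}\sum_{c\in C}\xi(c).
\]
\end{defn}

Thus $V_C\colon L^2(F)\to L^2(F')$ is an isometry and $\widehat{V_Cf}=P_C\hat f$. Consecutive steps $C,C'$ compose to the step $C+C'$; the losses add and the sums $P$ multiply. Functions on shapes may take values in any $\C^k$.

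\begin{defn}
Let $F_n$ be a F\o lner sequence of shapes, and let $C_n$ be steps from $F_n$ to $F_{n+1}$ with summable losses. Cutting and stacking (see \cite{P1}, and \cite{Da} for general groups) gives a free action on a probability space $X$. This space is an increasing union of towers of shapes $F_n$, and the columns of the $n$-th tower occupy the positions $F_n+c$, $c\in C_n$, in the next one. Such an action is said to have \emph{rank one}.
\end{defn}

For flows and transformations the shapes are intervals $[0,h)$, and $h$ is the \emph{height}. For other groups they will be products of a cube and a compact subgroup. Functions constant on levels give isometries $\iota_n\colon L^2(F_n)\to L^2(X)$ with $\iota_{n+1}V_{C_n}=\iota_n$, and the union of their ranges is dense.

Bourgain \cite{Bo} expressed the spectral type as a Riesz product $\prod|P_{C_n}|^2$ and proved that it is almost surely singular for Ornstein's random construction \cite{Or}. Rank one actions with Lebesgue spectrum are the subject of \cite{P1} for $\R$ and of \cite{P2} for $\R^d$. The latter paper notes that the method is tied to the field structure of $\R$. The flatness estimate of \cite{P1} has been disputed in \cite{A1}. Our proofs use no result of these three papers.

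\subsection{Flat trigonometric sums}

Ultraflat polynomials with unimodular coefficients were found by Kahane \cite{Ka}. Flat and ultraflat polynomials with coefficients $\pm1$ are constructed in \cite{O2,O3}. A rank one construction requires more, since one sequence of spacers must give a flat sum for all characters at once. We obtain this from the following statement.

\begin{thm}\label{words}
Let $p\ge2$ and $\eps>0$. For every large $N$ there are $a_0,\dots,a_{N-1}\in\Z/p$ and measurable maps $u\colon\T\to\{|z|=1\}$, $b\colon\T\to\Z/p$ such that every $\varphi\colon\Z/p\to\C$ with zero sum satisfies
\[
\Bigl\|N^{-1/2}\sum_{n<N}\varphi(a_n)e(nx)-u(x)\varphi(b(x))\Bigr\|_{\T}\le\eps\max|\varphi|.
\]
\end{thm}

\subsection{Flows with prescribed spectrum. Main results}

\begin{thm}\label{main}
Let $G=\R$ or $\Z$. Let $\Lambda\subset\hat G$ be a countable subgroup and $E\subset\hat G$ a Borel set satisfying \eqref{sym}. There is a rank one action of $G$ on a probability space whose group of eigenvalues is $\Lambda$ and whose spectral type has absolutely continuous part equivalent to Lebesgue measure on $E$. If \eqref{full} holds, the action can be chosen without singular continuous spectrum.
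\end{thm}

Both hypotheses are necessary, so we obtain a classification.

\begin{cor}\label{class}
Let $G=\R$ or $\Z$, and let $\sigma$ be a finite measure on $\hat G$ without singular continuous part. The following are equivalent.
\begin{itemize}
\item[(i)] $\sigma$ is the spectral type of a free ergodic probability preserving action.
\item[(ii)] $\sigma$ is the spectral type of a rank one action.
\item[(iii)] $\sigma$ has full support, its atoms form a group, and its class is invariant under reflection and under translation by that group.
\end{itemize}
\end{cor}

The existence statement of \cite{P1} is the case $G=\R$, $\Lambda=\{0\}$, $E=\R$. Other cases give a simple Lebesgue component together with any countable group of eigenvalues, and mixing rank one flows whose spectrum is absolutely continuous and carried by a set of finite measure. The choice $E=[-\frac14,\frac14]$, $\Lambda=\{0\}$ gives weakly mixing rank one flows and maps of mixed spectral type. In particular, the alternative ``singular, or with absolutely continuous part equivalent to Lebesgue measure'' (compare \cite{A2}) does not hold for all rank one maps.

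\begin{thm}\label{haar}
Every non-compact locally compact second countable abelian group has a rank one action on a probability space with simple Haar spectrum on the orthocomplement of the constants.
\end{thm}

\begin{rem}
The implication (i)$\Rightarrow$(ii) fails for general $\sigma$. An ergodic transformation with the spectral type of a Gaussian--Kronecker system has a Gaussian factor \cite{FS}. That factor is not of rank one \cite{dR}, whereas rank one passes to factors \cite{Fe}. We do not classify singular continuous types, and we do not prove the analogue of Theorem~\ref{main} for other groups. Our spacers, unlike the exponential staircases of \cite{P1}, are not given by a formula.
\end{rem}

{\it Sketch of the proof.}
We put the $j$-th column near the point $jH$ and displace it according to a law $\nu_j$, as Ornstein does. The displacements are read from the words of Theorem~\ref{words} instead of being drawn at random. Then $P_C$ is close to its expected value plus a bounded term, which has modulus one wherever all the $\hat\nu_j$ vanish. This gives flat steps. If the laws are modulated by a non-negative trigonometric polynomial $\chi$, the expected value has narrow peaks along arithmetic progressions through the frequencies of $\chi$. With $\chi=1+\cos2\pi\la x$, the peaks near $\pm\la$ can be placed at density points of $E$, and they collect a fixed share of the nearby spectral mass. With a Bochner--Fej\'er kernel $\chi$, the peaks create the eigenvalues.

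\section{Stationary phase and packing of arcs}

\subsection{Preliminary lemmas}

The first lemma is classical. Part (a) follows from the Fresnel integral and Parseval's identity. In (b), van der Corput's lemma \cite[Lemma 4.7]{Ti} replaces the sum by a bounded number of Fresnel integrals, with error $O(1)$.

\begin{lem}\label{fresnel}
{\rm(a)} The Fourier coefficients $\gamma_l$ of $e(\beta y^2/2)$ on $[0,1)$ satisfy
\[
\sum_l\bigl(|\gamma_l|-|\beta|^{-1/2}1_{(0,1)}(l/\beta)\bigr)^2\to0\qquad(|\beta|\to\infty).
\]
{\rm(b)} Fix $0<\beta<1$. The functions $N^{-1/2}|\sum_{0\le n<N}e(\beta n^2/(2N)-nx)|$ on $\T$ are uniformly bounded. They tend to $\beta^{-1/2}$ on $(0,\beta)$ and to $0$ outside $[0,\beta]$.
\end{lem}

The second is a special case of the Frankl--R\"odl--Pippenger theorem \cite[Theorem 4.7.1]{AS}, in its equivalent form for matchings.

\begin{lem}\label{nibble}
Fix $r\ge2$ and $c>0$. Consider $r$-uniform hypergraphs on $n\to\infty$ vertices, and numbers $D$ with $cn\le D\le n$. Suppose that all degrees are at most $D/c$, that all but $o(n)$ of them are $(1+o(1))D$, and that two vertices lie in at most one edge. Then some family of disjoint edges covers all but $o(n)$ vertices.
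\end{lem}

\subsection{Packing of arcs}

\begin{lem}\label{pack}
Let $S\subset\Z^d$ consist of $r\ge2$ pairwise linearly independent vectors. Let $\ell_k$, $k\in S$, be positive integers with sum $\ell$. For primes $q\to\infty$ there are $\alpha_1,\dots,\alpha_m\in\T^d$, with $m=(1-o(1))q/(2\ell)$, such that all the arcs
\[
\pm\bigl(k\cdot\alpha_j+(0,\ell_k/q)\bigr),\qquad k\in S,\ j\le m,
\]
are pairwise disjoint.
\end{lem}

\begin{proof}
A generic integer linear map to $\Z^2$ preserves pairwise independence, so we may take $d=2$. Fix a multiple $B$ of $\ell$. Cut the integers in $(0,q/2)$ into blocks of length $B$, with fewer than $B$ left over. For each block $I$ choose, uniformly and independently, a sign $\epsilon_I$ and an offset modulo $\ell$. Starting at this offset, tile the line periodically by intervals of lengths $\ell_k$ in a fixed order. Put into $X_k\subset\F_q$ the left ends of intervals of type $k$ that lie in $\epsilon_II$, and do this for every $I$.

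The sets $X_k$ are disjoint, and $|X_k|=\theta q+O(B)$ with $\theta=1/(2\ell)$. Apart from $O(B)$ exceptions, a residue lies in $X_k$ with probability $\theta$. These events are independent for residues in distinct sets $I\cup-I$.

Form a hypergraph on $\bigcup X_k$ whose edges are the sets $\{k\cdot\alpha:k\in S\}$, where $\alpha\in\F_q^2$ satisfies $k\cdot\alpha\in X_k$ for all $k$. For large $q$, degrees are at most $q$ and two vertices lie in at most one edge.

Fix $k$. On the space of pairs $(\alpha,\alpha')$ with $k\cdot\alpha=k\cdot\alpha'$, the $2r-1$ forms $k\cdot\alpha$, $k'\cdot\alpha$, $k'\cdot\alpha'$ $(k'\ne k)$ are pairwise independent. So their values lie in distinct sets $I\cup-I$, outside a proportion $O(B/q)$ of the pairs. Hence
\[
\mathbb E\sum_{x\in X_k}\deg x\sim\theta^rq^2,\qquad
\mathbb E\sum_{x\in X_k}(\deg x)^2\sim\theta^{2r-1}q^3 .
\]
For some outcome, therefore, $\sum_x(\deg x-\theta^{r-1}q)^2=o(q^3)$. Lemma~\ref{nibble} gives $(1-o(1))\theta q$ disjoint edges. Discard the $O(\ell q/B)$ edges having a vertex within $\ell$ of an end of its block. The points $\alpha/q$ of the remaining edges give disjoint arcs, because the reflected arcs fall in the unused blocks $-\epsilon_II$. Finally let $B\to\infty$ slowly.
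\end{proof}

\section{Words reproduced by the Fourier transform}

\subsection{Outline of the method}

We start from the fact that the Fourier transform of $\F_q^2$ permutes the lines through the origin, which underlies Dillon's partial spread construction \cite{Di}. We move this example to a torus, adjust the sizes of its coefficients by quadratic phases, and read it along pieces of parabolas whose frequencies sweep the arcs of Lemma~\ref{pack}. Quadratic phases are traditional in this subject \cite{Ka}. To the best of my recollection, their combination with an auxiliary torus and a hypergraph packing is the scheme used for signs in \cite{O2}, and I claim no novelty for that scheme. What we need in addition is that it treats a whole alphabet at once.

Let $\be_b$, $b\in\Z/p$, be the standard basis of $\C^{p}$. Let $z^\circ$ be the projection of $z\in\C^p$ to the vectors with zero sum, and put $\df(z)=\min_b|z^\circ-\be_b^\circ|$. Let $\cT\subset\C^{Kp}$ be the set of vectors with one coordinate of modulus one and all others zero.

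\begin{defn}
Let $Q$ be a finite subset of a discrete abelian group $Y$. A \emph{$(K,p,\delta)$-spread} on $Q$ consists of maps $A_i\colon Q\to\C^p$ and $a_i\colon Q\to\Z/p$, $i\le K$, such that
\[
\frac1{K|Q|}\sum_{i,n}|A_i(n)^\circ-\be_{a_i(n)}^\circ|^2\le\delta^2,\qquad
\|\dist(\hat A,\cT)\|_{L^4(\hat Y)}\le\delta,
\]
where $\hat A(x)=(K|Q|)^{-1/2}\bigl(\sum_{n\in Q}A_i(n)x(n)\bigr)_{i\le K}$.
\end{defn}

Given the $A_i$, suitable $a_i$ exist when the mean square of $\df(A_i(n))$ is at most $\delta^2$.

\subsection{Main construction}

Let $q$ be a prime power. Label the $q+1$ lines $l$ through the origin of $\F_q^2$ by letters $b(l)\in\Z/p$, as evenly as possible, and put
\[
\Psi(y)=\sum_l\bigl(1_l(y)-q^{-1}\bigr)\be_{b(l)} .
\]
A non-trivial character is trivial on exactly one line. So $\Psi$ has mean zero, each of its other Fourier coefficients has the form $q^{-1}\be_b$, and the mean of $|\Psi|^2$ is $1-q^{-2}$. Since $|(\sum_l\be_{b(l)})^\circ|\le\sqrt p$, the mean of $\df(\Psi)^2$ is $O(p/q^2)$.

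Call $\Phi\in L^2(\T^d;\R^p)$ \emph{$\delta$-good} if each Fourier coefficient is a multiple of some $\be_b$, and
\[
\|\df(\Phi)\|_2<\delta,\qquad \bigl|\|\Phi\|_2-1\bigr|<\delta .
\]

\begin{lem}\label{torus}
For $0<\delta<1$ there is a $\delta$-good trigonometric polynomial
\[
\Phi(y)=\sum_{k\in S}2\operatorname{Re}\bigl(c_ke(k\cdot y)\bigr)\be_{b(k)}
\]
on some $\T^d$, where $|S|\ge2$, the vectors of $S$ are pairwise linearly independent, and $|c_k|^2=t\,k\cdot v>0$ for some $t>0$ and $v\in\Z^d$.
\end{lem}

\begin{proof}
For a large prime $q$, the function $\Psi(\lfloor qy_1\rfloor,\lfloor qy_2\rfloor)$ on $\T^2$ is $\delta$-good and has mean zero, since its coefficients are scalar multiples of those of $\Psi$.

A \emph{shear} replaces $\Phi(y)$ by $\Phi(y+s(y'))$, where $y'$ ranges over a new torus. It preserves the distribution of values. The new coefficient at $(k,l)$ is the old one at $k$ times the $l$-th coefficient of $e(k\cdot s(y'))$. Thus shears preserve goodness, with the same margin in both inequalities. We apply two of them.

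First choose $w\in\R^2$ with $k\cdot w\notin\Z$ for all $k\in\Z^2\setminus\{0\}$, and put $s(y')=w\sum_{i\le D}1_{[0,1/2)}(y'_i)$. For $k\ne0$, the function $e(k\cdot s)$ is a tensor power of a unimodular function whose coefficients at $\pm1$ are non-zero. The sum of its squared coefficients over those $l$ with no coordinate $\pm1$ therefore tends to zero as $D\to\infty$. Taking $D$ large and truncating, we obtain a $\delta$-good trigonometric polynomial with only primitive frequencies. Choose an integer vector $v$ orthogonal to none of them. The set $S_1$ of frequencies with $k\cdot v>0$ is pairwise independent. Let $c_k$ be the corresponding scalar coefficients.

For $j\in S_1$ choose a real vector $w_j^0$ orthogonal to $j$ and to no other element of $S_1$. Put $w_j=w_j^0+\tau t_j\,j/|j|^2$. As $\tau\downarrow0$,
\[
\prod_{j\in S_1}|k\cdot w_j|\sim\tau t_k\prod_{j\ne k}|k\cdot w_j^0|=\tau\frac{|c_k|^2}{k\cdot v},
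\]
where the equality defines $t_k>0$. Fix a small $\tau$ and shear by $s(y')=\beta\sum_jw_j(y_j')^2/2$, $y'\in[0,1)^{S_1}$, with $\beta$ large. By Lemma~\ref{fresnel}(a), an arbitrarily small change in $L^2$ leaves only coefficients at $\pm(k,l)$, with $l$ in a box depending on $k$, and gives them squared modulus $|c_k|^2/\prod_j|\beta k\cdot w_j|$. Multiplication by factors close to one makes these numbers exactly proportional to $k\cdot v=(k,l)\cdot(v,0)$. The vectors $(k,l)$, $k\in S_1$, are again pairwise independent.
\end{proof}

\begin{lem}\label{spread}
Let $K\ge1$, $p\ge2$ and $\delta>0$.
\begin{itemize}
\item[(a)] For each $\rho\ge1$, every box in $\Z^\rho$ with sufficiently long sides carries a $(K,p,\delta)$-spread.
\item[(b)] If $K$ is a power of a prime $\ell$, then some group $Q=Y=\F_\ell^{\,\rho}$ carries one.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let first $Q=\{0,\dots,N-1\}$. Take $\Phi$ from Lemma~\ref{torus} with a much smaller $\delta$. Apply Lemma~\ref{pack} with $\ell_k=k\cdot v$ and a large $q$. Dropping a few points, assume that $K$ divides $m$. Cut each of the $K$ copies of $Q$ into $m/K$ pieces of length $N'=\lfloor NK/m\rfloor$, and put $A_i=0$ on the bounded remainder. On the $j$-th of the $m$ pieces use the values
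\[
\Phi\Bigl(y_j+n\alpha_j+\frac{n^2v}{2qN'}\Bigr),\qquad0\le n<N'.
\]
By averaging, $y_j$ can be chosen so that the mean square of $\df$ on this piece is at most $\|\df(\Phi)\|_2^2$.

Now $\hat A$ is a sum of $2m|S|$ terms, indexed by $j$ and $\pm k$, and each is a scalar function times a basis vector of $\C^{Kp}$. Let $N\to\infty$. By Lemma~\ref{fresnel}(b), each term is bounded and tends to zero outside the closure of its own arc. On that arc its squared modulus tends to
\[
\frac{|c_k|^2q}{m\ell_k}=\frac{tq}{m}=\|\Phi\|_2^2\,\frac q{2\ell m},\qquad \ell=\sum_k\ell_k .
\]
This number is close to one. The arcs are disjoint, and their total length $2\ell m/q$ is close to one as well. Bounded convergence finishes the case $\rho=1$.

To add a coordinate, take a spread $(A',a')$ with $K=1$ on the new side. Use $A_i(n)*A'(n')$ and $a_i(n)+a'(n')$, where $*$ is convolution on $\Z/p$. We have $(z*z')^\circ=z^\circ*z'^\circ$ and $\be_b*\be_{b'}=\be_{b+b'}$, and the transforms are convolved in the same way. By Fubini's theorem the result is a $(K,p,O_p(\delta))$-spread.

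(b) Let $q$ be a large power of $\ell$, and let $Y'$, $Y''$ be elementary abelian of orders $q^4$ and $q^2/K$. View $\hat Y'$ as a plane over $\F_{q^2}$ and choose $q^2$ lines $W_{i,y}$ through its origin, indexed by $i\le K$ and $y\in Y''$. Let $A_i(\cdot,y)$ be the pull-back of $\Psi$ under $Y'\to\hat W_{i,y}\cong\F_q^2$. On $Y=Y'\times Y''$ we then have $\hat A(x',x'')\in\cT$ if $x'$ is a non-zero point of a chosen line. On the remaining set, of measure $q^{-2}$, we have $\hat A=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{words}]
Take a $(1,p,\delta)$-spread on $\{0,\dots,N-1\}$, and let $u(x)\be_{b(x)}$ be a point of $\cT$ nearest to $\hat A(x)$. The functional $z\mapsto\sum\varphi(b)z_b$ depends only on $z^\circ$. By Parseval's identity the error is at most $2\delta\sqrt p\max|\varphi|$.
\end{proof}

\subsection{From words to spacers}

\begin{lem}\label{transfer}
Let $(A_i,a_i)$ be a $(K,p,\delta)$-spread on $Q\subset Y$, with $\delta\le1$. Let $F\subset G$ be a shape and $f\in L^2(F)$. Suppose that $\omega\colon Q\to G$ and $x_i,s_{i,b}\in G$ satisfy the following conditions.
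\begin{itemize}
\item[(i)] The $K|Q|$ cells $x_i+\omega(n)+\bigcup_b(s_{i,b}+F)$ are disjoint.
\item[(ii)] The inner product of $f(\cdot-\omega(n_1)-\omega(n_2))$ and $f(\cdot-\omega(n_3)-\omega(n_4))$ is $\|f\|^2$ if $n_1+n_2=n_3+n_4$, and is zero otherwise.
\end{itemize}
Put $\nu_i=p^{-1}\sum_b\delta_{s_{i,b}}$ and
\[
C=\{x_i+\omega(n)+s_{i,a_i(n)}\},\qquad
M(\xi)=|C|^{-1/2}\sum_{i,n}\xi(x_i+\omega(n))\,\hat\nu_i(\xi).
\]
Then there is a measurable $R$ with $\bigl||R|-1\bigr|\le\max_i|\hat\nu_i|$ and
\[
\|(P_C-M-R)\hat f\|=O_{K,p}(\delta)\|f\| .
\]
For a given spread, it suffices that (ii) hold up to a small enough multiple of $\|f\|^2$. If $Q$ is a box in $\Z^\rho$ and $\omega$ is a homomorphism, then also
\[
|C|^{-1/2}\sup|P_C-M|\le\sqrt p\,\delta+O_{K,p,\rho}(|Q|^{-1/4}).
\]
\end{lem}

\begin{proof}
Put $\varphi_{i,b}(\xi)=\xi(x_i)(\xi(s_{i,b})-\hat\nu_i(\xi))$. Then
\[
P_C-M=|C|^{-1/2}\sum_{i,n}\xi(\omega(n))\sum_b\varphi_{i,b}\,(\be_{a_i(n)})_b,
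\]
and $\sum_b\varphi_{i,b}z_b=\sum_b\xi(x_i+s_{i,b})z^\circ_b$ for every $z$. Replace $\be_{a_i(n)}$ by $A_i(n)$. The change in $(P_C-M)\hat f$ is the transform of a sum of functions supported in different cells, so its norm is at most $\sqrt p\,\delta\|f\|$. The pointwise change in $P_C-M$ is at most $\sqrt p\,\delta|C|^{1/2}$. The new expression is $\sum_{i,b}\varphi_{i,b}\tilde A_{i,b}(\xi)$, where $\tilde A$ is defined like $\hat A$, with $\xi(\omega(n))$ in place of $x(n)$.

On $\C^{Kp}$ consider the polynomial
\[
\cD(z)=(|z|^2-1)^2+\sum_{v\ne w}|z_v|^2|z_w|^2 .
\]
With $d=\dist(z,\cT)$ we have $\cD(z)=O(d^2+d^4)$. We also have $d^2\le8\cD(z)$. This is clear for $|z|^2\le1/2$. Otherwise put $\mu=\max|z_v|$ and $t=|z|^2-\mu^2$; then $t\le2\cD$ and $d^2=(\mu-1)^2+t\le2(|z|-1)^2+3t\le8\cD$.

Expanding and using (ii), with $n_2=n_4$ for the quadratic terms, we get
\[
\int_{\hat G}|\hat f|^2\,\cD(\tilde A)=\|f\|^2\int_{\hat Y}\cD(\hat A)=O(\delta^2)\|f\|^2 .
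\]
The expansion is finite, so the bound survives small errors in (ii). Let $u\be_{i,b}$ be a point of $\cT$ nearest to $\tilde A(\xi)$, and put $R(\xi)=u\varphi_{i,b}(\xi)$. This proves the first estimate.

For the last one, note that $\tilde A(\xi)$ is then a value of $\hat A$. The square of a coordinate of $\hat A$ has at most $2^\rho|Q|$ terms and $L^2$ norm at most $4$. So the coordinate is bounded by $2(2^\rho|Q|)^{1/4}$.
\end{proof}

\subsection{Sums with prescribed peaks}

To allow laws that vary almost periodically with the column, we cut an interval into a bounded number of generalized progressions.

\begin{lem}\label{gap}
Let $\theta\in\R^r$ and $0<\delta<1$. There are $K,\rho\ge1$ and infinitely many $N$ for which one can find a box $Q\ni0$ in $\Z^\rho$, a homomorphism $(\gamma,w)\colon\Z^\rho\to\Z\times\Z^r$ and integers $j_1,\dots,j_K$ such that:
\begin{itemize}
\item[(i)] the numbers $j_i+\gamma(n)$, $n\in Q$, are distinct, lie in $[1,N]$, and $K|Q|\ge(1-\delta)N$;
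\item[(ii)] $\gamma(n)\ne0$ and $|\gamma(n)\theta-w(n)|<\delta$ for every non-zero $n\in Q+Q-Q-Q$;
\item[(iii)] all sides of $Q$ tend to infinity with $N$.
\end{itemize}
\end{lem}

\begin{proof}
The lattice $\{(j/N,j\theta-w):j\in\Z,\ w\in\Z^r\}$ has covolume $1/N$. By Hermite's reduction theorem it has a basis $b_1,\dots,b_{r+1}$ with $\prod|b_i|=O_r(1/N)$. The distance from $b_i$ to the span of the others is then comparable to $|b_i|$. The lattice contains $r+1$ independent vectors of bounded length, so the $b_i$ are bounded. Along a subsequence, $b_1,\dots,b_\rho$ tend to zero and the others stay away from zero, with $\rho\ge1$.

For a small $\delta'$ let $Q=\Z^\rho\cap\prod_{i\le\rho}[0,\delta'/|b_i|)$, and define $\gamma,w$ by $\sum n_ib_i=(\gamma(n)/N,\gamma(n)\theta-w(n))$. Then (iii) holds, and $|Q|\ge cN$ with $c>0$ independent of $N$. For $n$ as in (ii) this vector is non-zero and shorter than $2(r+1)\delta'<\delta$, which implies (ii).

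Translates of the image of $Q$ tile the lattice. The integers in $[1,N]$ correspond bijectively to the lattice points in $(0,1]\times(z+[0,1)^r)$. Choose $z$ so that the boundary of the cube is null for the limiting distribution of $j\theta$ in $\T^r$. Keep the tiles lying entirely in this region. The points lost are within $(r+1)\delta'$ of its boundary, so their proportion is less than $\delta$ if $\delta'$ is small and $N$ is large. At most $1/c$ tiles are kept, and along a subsequence their number $K$ is constant.
\end{proof}

For the rest of this section $G=\R$ or $\Z$. Let
\[
\chi(x)=\sum_{\la\in L}c_\la e(-\la x)\ge0,\qquad c_0=1,
\]
be a trigonometric polynomial on $G$. Let $0<\eta<1/2$ be such that the intervals $(\la-\eta,\la+\eta)$, $\la\in L$, are disjoint in $\hat G$, and let $U$ be their union. With $\Delta(\xi)=(1-|\xi|/\eta)_+$ and a real $H>0$, put
\begin{equation}\label{mean}
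M_N(\xi)=\sum_{\la\in L}c_\la\,\Delta(\xi-\la)\,N^{-1/2}\sum_{j=1}^Ne\bigl(jH(\xi-\la)\bigr).
\end{equation}
On $\T$, the difference $\xi-\la$ is read as its representative of least modulus. Note that $M_N=0$ outside $U$.

\begin{lem}\label{basic}
For $\eps>0$ there is $m=m(\eps,\eta,\sup\chi)$ with the following property. Let $H\ge h+m$, let $f\in L^2([0,h))$, and let $\Omega\subset\hat G$ be compact. For infinitely many $N$ there are a step $C$ from height $h$ to height $\lceil(N+1)H\rceil$, with $|C|=N$, and a function $R$ such that $|R|\le2$, $|R|=1$ outside $U$, and
\[
\|(P_C-M_N-R)\hat f\|\le\eps\|f\|,\qquad\sup_\Omega|P_C-M_N|\le\eps\sqrt N .
\]
The loss tends to $\log(H/h)$ as $N\to\infty$.
\end{lem}

\begin{proof}
Let $\kappa(x)=\eta\,(\sin\pi\eta x/\pi\eta x)^2$, whose transform on $\R$ is $\Delta$. The measure $\mu_j=\kappa(x-jH)\chi(x)\,dx$ on $G$ has transform $\sum_\la c_\la\Delta(\xi-\la)e(jH(\xi-\la))$; for $\Z$ this is Poisson's formula. So $\mu_j$ is a probability measure, $\hat\mu_j=0$ outside $U$, and $M_N=N^{-1/2}\sum\hat\mu_j$.

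Fix $\eps'$ much smaller than $\eps$. The function $k(s)=\sup\chi\cdot\sup_{|t|\le2}\kappa(s-t)$ is integrable on $G$. Choose an integer $m'$ with $\int_{|s|>m'}k<\eps'$, and put $m=2m'+4$. Enlarge $\Omega$ so that $\|\hat f\|_{\hat G\setminus\Omega}\le\eps'\|f\|$.

Apply Lemma~\ref{gap} to $\theta=(H,(H\la)_{\la\in L})$, using real representatives, with a small $\delta\le\eps'^2$. If $G=\R$, put $\omega=H\gamma$ and $x_j=jH$. If $G=\Z$, let $\omega$ be the first coordinate of $w$, put $x_j=\lfloor j_iH\rfloor+\omega(n)$ for $j=j_i+\gamma(n)$, and put $x_j=\lfloor jH\rfloor$ for the uncovered $j$. In both cases $|x_j-jH|\le2$. The cells $x_j+[-m',m'+h)$ are therefore disjoint and lie in the new tower.

Let $\nu_j$ be $\mu_j$ translated by $-x_j$. Its density is at most $k$. For $n\in Q$ we have $|\omega(n)-\gamma(n)H|<\delta$, and each $\la\omega(n)$ is within $O(\delta)$ of an integer. Hence, for small $\delta$, the measures $\nu_{j_i+\gamma(n)}$ and $\nu_{j_i}$ differ by at most $\eps'$ in total variation. We now modify the $\nu_j$ twice.

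First move the mass outside $[-m',m']$ to the origin. All the changes are dominated by one positive measure $\tau$ of mass at most $2\eps'$. The change in $N^{-1/2}\sum_j(\nu_j*f)(\cdot-x_j)$ is dominated by $\tau*N^{-1/2}\sum_j|f|(\cdot-x_j)$. So $M_N\hat f$ changes by at most $2\eps'\|f\|$ in norm.

Next approximate the truncated $\nu_{j_i}$ by a measure $\nu_i'=p^{-1}\sum_b\delta_{s_{i,b}}$ on $G\cap[-m',m']$, so that the transforms differ by at most $\eps'$ on $\Omega$. Here $p$ depends only on $m'$, $\eps'$ and $\Omega$. Use $\nu_i'$ for all $j=j_i+\gamma(n)$, and use the point mass at $0$ for the uncovered $j$. These changes take place in disjoint cells, so $M_N\hat f$ changes by $O(\eps')\|f\|$. The two modifications together change $M_N$ by $O(\eps')\sqrt N$ on $\Omega$.

Apply Lemma~\ref{transfer} to $\omega$, $x_{j_i}$ and $s_{i,b}$, and add the uncovered points $x_j$ to the resulting set. Condition (ii) of that lemma holds because $|\omega(n)|\ge H-1\ge h$ for non-zero $n\in Q+Q-Q-Q$. Since $K$, $p$ and $\rho$ are fixed, Lemma~\ref{spread} lets its errors tend to zero as $N\to\infty$. The normalizing factor $(K|Q|/N)^{1/2}$ is $1-O(\eps')$. Finally $|\hat\nu_i'|\le3\eps'$ on $\Omega\setminus U$, so giving $R$ modulus exactly one outside $U$ costs $O(\eps')\|f\|$.
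\end{proof}

\section{Convergence of Riesz products}

\subsection{Preliminary lemmas}

Consider a rank one construction, and write $P_n=P_{C_n}$, $V_n=V_{C_n}$. Fix a real unit function $g\in L^2(F_1)$ whose transform has no zeros. For instance, take a translate of a rapidly convergent positive combination of the autocorrelations of an approximate identity. Each $F_n$ supports a translate $g_n$ of $g$.

The next lemma is the Riesz product formula of \cite{Bo,P1}.

\begin{lem}\label{riesz}
For scalar $f\in L^2(F_n)$, the measures $|\hat fP_n\cdots P_{k-1}|^2d\xi$ converge weakly to $\sigma_{\iota_nf}$, and $\sigma_{\iota_nf}=|\hat f/\hat g|^2\sigma_{\iota_ng_n}$. The action has simple spectrum and is ergodic.
\end{lem}

\begin{proof}
Let $f^{(k)}=V_{k-1}\cdots V_nf$. For fixed $t$, the correlations $\langle\hat T^t\iota_nf,\iota_nf\rangle$ and $\langle f^{(k)}(\cdot-t),f^{(k)}\rangle$ differ only through the levels that $t$ moves out of $F_k$. The measure of these levels tends to zero. L\'evy's continuity theorem gives the convergence, and the formula follows. By polarization, the mixed spectral measure of $\iota_nf$ and $\iota_ng_n$ is $(\hat f/\hat g_n)\sigma_{\iota_ng_n}$. So $\iota_nf$ lies in the cyclic space of $\iota_ng_n$. These cyclic spaces increase and have dense union. Hence the spectrum is simple, and in particular invariant functions are constant.
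\end{proof}

By a diagonal enumeration carried out during the construction, we also choose real unit functions $\phi_n\in L^2(F_n)$ such that every tail of $(\iota_n\phi_n)$ is dense in the real unit sphere of $L^2(X)$. Define \emph{test vectors}
\[
f_1=(g_1,\phi_1),\qquad f_{n+1}=(V_nf_n,\,g_{n+1},\,\phi_{n+1}).
\]
Their norms $\sqrt{2n}$ are known in advance. Fix increasing compact sets $\Omega_n\subset\hat G\setminus\{0\}$ whose interiors cover $\hat G\setminus\{0\}$.

\begin{lem}\label{conv}
Let $E_n\supset E$ be Borel sets with $|E_n\setminus E|\to0$. Suppose that
\[
\|(1-|P_n|)_+\hat f_n\|_{E\cap\Omega_n}\le2^{-n},\qquad\|P_n\hat f_n\|_{\Omega_n\setminus E_n}\le2^{-n}.
\]
Then the absolutely continuous part of the spectral type is equivalent to $1_E\,d\xi$. If $E_n=E$ for all $n$, the spectral type is $\delta_0+1_E\,d\xi$.
\end{lem}

\begin{proof}
Let $f$ be a component of $f_n$, let $\psi_k=|\hat fP_n\cdots P_{k-1}|$, and let $\Omega$ be one of the $\Omega_j$. On $E\cap\Omega$ put $d_k=\sum_{i\ge k}(\psi_i-\psi_{i+1})_+$. Then $\|d_k\|\le2^{1-k}$ for $k\ge\max(n,j)$. The sequence $\psi_k-d_k$ is increasing and bounded in $L^2$. So $\psi_k$ converges in $L^2(E\cap\Omega)$ to some $\psi\ge\psi_k-d_k$, and $\sigma_{\iota_nf}\ge\psi^21_{E\cap\Omega}\,d\xi$.

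Take $f=g_n$ with $n\ge j$. On the part of $E\cap\Omega$ where the density of the spectral type vanishes, we get $|\hat g|\le d_n$. Letting $n\to\infty$ shows that this part is null.

For any $f$, the functions $\psi_k$ tend to zero in measure on $\Omega\setminus E$. By Lemma~\ref{riesz}, the density of $\sigma_{\iota_nf}$ is $\psi_k^2|\hat g|^{-2}$ times the density of $\sigma_{\iota_kg_k}$, and the latter has integral at most one. Hence the former vanishes almost everywhere outside $E$.

If $E_n=E$, then $\psi_k^2$ converges in $L^1(\Omega)$, so $\sigma_{\iota_nf}$ is absolutely continuous away from $0$. The components of the test vectors span a dense subspace, and the lemma follows.
\end{proof}

\subsection{Haar spectrum}

\begin{proof}[Proof of Theorem~\ref{haar}]
By the structure theorem, $G$ is an increasing union of open subgroups $G_j\cong\R^{a}\times\Z^{b}\times D$, with $D$ compact and $b$, $D$ depending on $j$. We may assume that either all or none of them are compact. In the non-compact case, a \emph{cube} is a set $[-h,h)^{a+b}\times D$ in some $G_j$, with $h$ a positive integer. In the compact case, a cube is a compact open subgroup containing $G_1$. If, in that case, $G/G_1$ has finite exponent, we first enlarge $G_1$ so that every primary component of $G/G_1$ is infinite or trivial.

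Given a compact $\Omega\not\ni0$ and $\eps>0$, there is a measure $\nu=p^{-1}\sum_b\delta_{s_b}$ with $|\hat\nu|\le\eps$ on $\Omega$. Indeed, choose finitely many $t_j$ such that no $\xi\in\Omega$ is trivial on all of them, and take a high power of the convolution of the measures $(\delta_0+\delta_{t_j})/2$. Let $J\ni0$ be the support of $\nu$.

\emph{Claim.} Let $F+J\subset F'$, where $F$ and $F'$ are cubes. Let $f\in L^2(F)$, and let $Z\subset G$ be compact. There is a step $C$ from $F$ to a cube $F''$, of loss at most $\log(|F'|/|F|)+\eps$, such that
\[
\|(|P_C|-1)\hat f\|_\Omega\le3\eps\|f\|,
\]
and $F''+Z$ lies in a cube of measure at most $(1+\eps)|F''|$.

We use Lemma~\ref{transfer} with $s_{i,b}=s_b$. Then $\|M\hat f\|_\Omega\le\eps\|f\|$ and $||R|-1|\le\eps$ on $\Omega$. It suffices to fill nearly all of $F''$ by disjoint sets $F'+x_i+\omega(n)$, with (ii) of that lemma valid, $K$ bounded, and spreads of arbitrary accuracy. Let $G'$ be one of the $G_j$ containing $F'$ and $Z$. There are three cases.

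\emph{1. The $G_j$ are non-compact.} The cube $F'$ tiles its own subgroup $G_k$ by a lattice, and we may assume $G_k\subset G'$. Adjoin to this lattice lifts of a basis of a free subgroup of finite index in $G'/G_k$. We obtain a cocompact lattice $\omega(\Z^\rho)$ in $G'$, with $\omega$ injective and $\rho\ge1$, and a finite set $X_0$ such that the translates of $F'$ by $X_0+\omega(\Z^\rho)$ tile $G'$. Let $Q=\{0,\dots,N-1\}^\rho$. The translates of $F'+X_0+\omega(Q)$ by $\omega(N\Z^\rho)$ tile $G'$ and have diameter $O(N)$. Fix a large integer $B$, and let $F''$ be the cube in $G'$ with $h=BN$. It is nearly filled by a number of these tiles that stays bounded as $N\to\infty$. Apply Lemma~\ref{spread}(a).

\emph{2. The $G_j$ are compact and $G/G_1$ has infinite exponent.} Take $\gamma$ of large order $n$ modulo $G'$. Put $F''=G'+\Z\gamma$, $Q=\{0,\dots,\lfloor n/2\rfloor-1\}$ and $\omega(j)=j\gamma$. Then (ii) holds, and $K=2[G':F']$ translates of $F'+\omega(Q)$ fill $F''$ up to one coset of $G'$. Apply Lemma~\ref{spread}(a).

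\emph{3. The $G_j$ are compact and $G/G_1$ has finite exponent.} Let $\ell$ be a prime dividing this exponent. If it is the only one, $[G':F']$ is a power $K$ of $\ell$. If there is another prime $\ell'$, enlarging $G'$ multiplies the index by any chosen power of $\ell'$. As $\log\ell'/\log\ell$ is irrational, we can arrange that $K\le[G':F']\le(1+\eps)K$ for a power $K$ of $\ell$. Let the $x_i$ represent $K$ cosets of $F'$ in $G'$, and fix a sufficiently accurate spread on $\F_\ell^{\,\rho}$ by Lemma~\ref{spread}(b).

There is an infinite sequence $\gamma_j$ whose images in $G/G'$ are independent and of order $\ell$. The elements $\ell\gamma_j$ lie in the compact group $G'$. Passing to differences of disjoint pairs in a subsequence, we may assume that $\ell\gamma_j\to0$. Take $\rho$ distant terms, put $\omega(n)=\sum n_j\gamma_j$ with $0\le n_j<\ell$, and let $F''$ be generated by these terms and $G'$. Condition (ii) then holds with arbitrarily small error. This proves the claim.

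Now take $\eps_n=2^{-n}/(3\sqrt{2n})$, and let $J_n$ correspond to $\Omega_n$ and $\eps_n$. Let $Z_n$ be increasing compact neighbourhoods of $0$ whose interiors cover $G$. Start from a large cube, and apply the claim successively to $f_n$ with $Z=J_{n+1}+Z_n$. The cubes form a F\o lner sequence and the losses are summable. Lemmas~\ref{riesz} and~\ref{conv}, with $E=\hat G$, finish the proof.
\end{proof}

\subsection{Moving spectral mass to a given set}

From now on $G=\R$ or $\Z$. A \emph{window} is a set $\Omega=\{a\le|\xi|\le b\}$ with $0<a<b$, where $b\le1/2$ on the circle. We take the $\Omega_n$ to be windows. A set is \emph{thick} if it meets every interval in positive measure.

\begin{lem}\label{ap}
Let $E\subset\R$ be thick and let $k_0\ge0$. Every non-empty open set $W\subset\R^2$ contains a point $(\la,\beta)$ such that all the $\la+k\beta$, $|k|\le k_0$, are density points of $E$.
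\end{lem}

\begin{proof}
Replace $E$ by the set of its density points. Let $\varphi\ge0$ be continuous, non-zero and compactly supported in $W$. We show by induction that $I_S=\iint\varphi\prod_{k\in S}1_E(\la+k\beta)>0$ for every finite $S\subset\Z$. For $j\notin S$, the function
\[
w(u)=\int\varphi(u-j\beta,\beta)\prod_{k\in S}1_E\bigl(u+(k-j)\beta\bigr)\,d\beta
\]
is continuous, because $k\ne j$ and translation is continuous in $L^1_{\rm loc}$. Its integral is $I_S>0$, so it is positive on an interval. Hence $I_{S\cup\{j\}}=\int_Ew>0$.
\end{proof}

In the next two lemmas $E$ is thick and symmetric, $\Omega$ is a window, and $f\in L^2([0,h))$ has real components and norm one. Thus $|\hat f|$ is even.

\begin{lem}\label{local}
Let $\eta<a$ and $I=(\xi_0-2\eta,\xi_0+2\eta)\subset(a,b)$, and put $I'=(\xi_0-\eta/4,\xi_0+\eta/4)$. If $h\ge h_0(\eps,\eta)$, there are steps $C$ to arbitrarily large heights, of loss less than $\eps$, with
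\[
\|(|P_C|-1)\hat f\|_{\Omega\setminus(I\cup-I)}\le\eps,\qquad
\|P_C\hat f\|_{E\cap I}\ge\tfrac14\|\hat f\|_{I'}-5\eps .
\]
\end{lem}

\begin{proof}
We use Lemma~\ref{basic} with $\chi=1+\cos2\pi\la x$, where $|\la-\xi_0|<\eta$, and with $H=1/\beta\in(h+m,h+m+1)$. The number $m$ does not depend on $\la$. For large $h$ the loss is small and $\beta<\eta/4$. The first inequality holds because $U\cap\Omega\subset I\cup-I$. Put
\[
S(\la,\beta)=\frac\beta4\sum_k\Delta(k\beta)^2|\hat f(\la+k\beta)|^2 .
\]
Since $\Delta\ge1/2$ on $[-\eta/2,\eta/2]$, the mean of $S$ over $\la\in(\xi_0,\xi_0+\beta)$ is at least $\frac1{16}\|\hat f\|^2_{I'}$. So $\sqrt S>\frac14\|\hat f\|_{I'}-\eps$ on a non-empty open set of admissible pairs $(\la,\beta)$. By Lemma~\ref{ap}, applied to the lift of $E$ if $G=\Z$, choose such a pair for which all the $\la+k\beta$ with $|k\beta|<\eta$ are density points of $E$.

Let $W\subset I$ be a neighbourhood of these points with $\|\hat f\|_W<\eps$. On $I$, the function $|M_N|^2$ is $\frac14\Delta(\xi-\la)^2$ times the Fej\'er kernel evaluated at $H(\xi-\la)$. The Fej\'er--Lebesgue theorem gives $\|M_N\hat f\|^2_{E\cap W}\to S$. Since $\|R\hat f\|_W\le2\eps$, the second inequality holds for large $N$.
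\end{proof}

\begin{lem}\label{move}
Let $0<\eps<1$. If $h\ge h_0(\eps,\Omega)$, there are steps $C$ to arbitrarily large heights, of loss at most $\eps$, with
\[
\|(1-|P_C|)_+\hat f\|_{E\cap\Omega}\le\eps,\qquad
\|P_C\hat f\|_{\Omega\setminus E}\le\eps,\qquad
\sup_\Omega|P_C|\le\tfrac12|C|^{1/2}.
\]
\end{lem}

\begin{proof}
We first prove the lemma with the second inequality replaced by
\begin{equation}\label{gain}
\|P_C\hat f\|^2_{E\cap\Omega}\ge\|\hat f\|^2_{E\cap\Omega}+\tfrac1{128}\|\hat f\|^2_{\Omega\setminus E}-\eps .
\end{equation}
Let $\psi=|\hat f|$, and let $\delta$ be a small constant times $\eps$. Choose disjoint intervals $I_1,\dots,I_r\subset(a,b)$ of a common small length $4\eta$. Let $O$ be the union of the $\pm I_i$, and $O'$ the union of the $\pm I_i'$. Since $\psi$ is continuous, we can arrange that
\[
\|\psi\|_{O\triangle(\Omega\setminus E)}\le\delta,\qquad\|\psi\|_{O'}^2\ge\tfrac18\|\psi\|^2_O-\delta .
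\]

Begin with a step given by Lemma~\ref{basic}, with $\chi=1$, accuracy $\delta$, and $a/2$ in the role of $\eta$. It changes $\psi$ by at most $\delta$ in $L^2(\Omega)$, and its loss is less than $\delta$ if $h\ge h_0(\eps,\Omega)$. It satisfies the third inequality, which is preserved by composition with further steps. Make its height so large that Lemma~\ref{local} applies with accuracy $\delta/r$, and apply that lemma to $I_1,\dots,I_r$ in turn. The total loss is at most $2\delta$.

Let $\psi'$ be the modulus of the final transform. On $\pm I_i$, let $\psi^-$ and $\psi^+$ be the moduli just before and just after the step devoted to $I_i$. That step changes the modulus by at most $\delta/r$ on the rest of $\Omega$. Therefore
\[
\|\psi'-\psi\|_{\Omega\setminus O}\le2\delta,\qquad\|\psi^--\psi\|_O\le2\delta,\qquad\|\psi'-\psi^+\|_O\le\delta .
\]
Lemma~\ref{local} and evenness also give $\|\psi^+\|_{E\cap O}\ge\frac14\|\psi^-\|_{O'}-O(\delta)$. These estimates yield \eqref{gain}, as well as $\|(\psi-\psi')_+\|_{E\cap\Omega}\le3\delta$.

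Now apply this weaker statement with accuracy $\eps^3/257$, each time reaching a height large enough for the next application. Repeat as long as the current transform has norm greater than $\eps$ on $\Omega\setminus E$. Each repetition raises the squared norm on $E\cap\Omega$ by at least $\eps^2/256$, and that quantity never exceeds one. So there are at most $257/\eps^2$ applications, and their composition is the required step.
\end{proof}

For the treatment of eigenvalues, put $u_{\xi,n}=h_n^{-1/2}e(-\xi x)1_{[0,h_n)}$, where $h_n$ is the $n$-th height. If $C_n$ has loss $l_n$, then
\begin{equation}\label{eig}
\langle V_nu_{\xi,n},u_{\xi,n+1}\rangle=\exp(-l_n/2)\,|C_n|^{-1/2}P_n(\xi).
\end{equation}

\begin{lem}\label{trivial}
Theorem~\ref{main} holds for $\Lambda=\{0\}$.
\end{lem}

\begin{proof}
Condition \eqref{full} now says that $E$ is thick. In that case put $E_n=E$. Otherwise let $E_n$ be the union of $E$ and a symmetric open dense set of measure less than $2^{-n}$. Obtain $C_n$ from Lemma~\ref{move}, applied to $E_n$, $\Omega_n$ and $f_n/\sqrt{2n}$ with $\eps=2^{-n}/\sqrt{2n}$. The threshold $h_0$ does not depend on the function, so each height can be made large enough for the next step. Lemma~\ref{conv} gives everything except the absence of eigenvalues when $E$ is not thick.

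Suppose that $\xi\ne0$ is an eigenvalue. The projection of its eigenfunction to $\iota_nL^2(F_n)$ is a multiple of $\iota_nu_{\xi,n}$, and these projections converge to the eigenfunction. So the modulus of \eqref{eig} tends to one. But it is at most $1/2$ once $\xi\in\Omega_n$.
\end{proof}

\subsection{Spectral type in the presence of eigenvalues}

\begin{lem}\label{dense}
Theorem~\ref{main} holds for $G=\Z$, $E=\T$ and every countable group $\Lambda$.
\end{lem}

\begin{proof}
\emph{One step.} Apply Lemma~\ref{basic} with $L\subset\Lambda$, $\Omega=\T$ and $\eps\le1/2$. Choose $H$ so that $k/H\notin\Lambda$ modulo one for every $k\ne0$; this excludes only countably many values. Then the finite set
\[
Z=\{\la+k/H:\la\in L,\ 0<|k|\le\eta H\}
\]
is disjoint from $\Lambda$. With $u_\la$ the normalized exponentials on the new tower, put
\[
\beta_\la=H^{-1/2}c_\la\hat f(\la),\qquad b=\sum_{\la\in L}\beta_\la u_\la,\qquad r=V_Cf-b .
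\]
Neither $Z$ nor $\beta_\la$ depends on $N$.

Let $W$ be closed and disjoint from $Z$. At $\xi=\la+t/(NH)$, both $N^{-1/2}M_N\hat f$ and $N^{-1/2}\hat b$ tend to $c_\la\hat f(\la)\int_0^1e(ty)\,dy$, locally uniformly in $t$. On $W$, both $M_N\hat f$ and $\hat b$ are $O(N^{-1/2}/\dist(\xi,L))$. Hence $\|M_N\hat f-\hat b\|_W\to0$, and for large $N$
\begin{equation}\label{rest}
\|\hat r\|_W\le2\|\hat f\|_W+2\eps\|f\|.
\end{equation}

The transform $\hat b$ concentrates at $L$, while $R\hat f$ has small norm on small neighbourhoods of $L$. So $\lim\|b\|\le\liminf\|P_C\hat f\|_U+\eps\|f\|$, and $\|r\|\le3\|f\|$ for large $N$. The bound for $b$ also holds for each component separately, with the same error $\eps\|f\|$.

Suppose that a component $\varphi$ of $f$ has $\|\hat\varphi\|_U\le\delta$. Outside $U$, the functions $|P_C\hat\varphi|$ and $|\hat\varphi|$ differ by at most $\eps\|f\|$ in norm. As $V_C$ is an isometry, $\|P_C\hat\varphi\|_U^2\le\delta^2+2\eps\|f\|^2$. For large $N$ the corresponding components of $b$ and $r$ therefore satisfy
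\begin{equation}\label{stable}
\|b_\varphi\|+\bigl\||\hat r_\varphi|-|\hat\varphi|\bigr\|=O\bigl(\delta+\sqrt\eps\,\|f\|\bigr),
\end{equation}
with an absolute constant.

\emph{The induction.} Enumerate $\Lambda=\{\la_1,\la_2,\dots\}$, with repetitions allowed. In this proof the test vectors are
\[
f_1=(g_1,\phi_1),\qquad f_{n+1}=(r_n,\,g_{n+1},\,\phi_{n+1}),
\]
where $V_nf_n=b_n+r_n$ is the splitting above. Thus $\|f_n\|\le4^n$. Start with $\eps_1=1/64$, $\chi_1=1$, $\eta_1=1/4$, $\Lambda_1=\{0\}$ and a large $h_1$.

Suppose that $\eps_n,\chi_n,\eta_n$, the number $m_n$ of Lemma~\ref{basic}, and a height $h_n\ge2(m_n+1)/\eps_n$ are given. Choose an admissible $H\in(h_n+m_n,h_n+m_n+1)$. This fixes $Z_n$ and $B_n=\sum|\beta_\la|$. Before choosing $N$, we fix the parameters of the next step.
\begin{itemize}
\item Take $\eps_{n+1}\le\eps_n/64$ with $B_n\sqrt{\eps_{n+1}}\le2^{-n}$, and put $\Lambda_{n+1}=\Lambda_n\cup L_n\cup\{\la_n\}$.
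\item Take $\chi_{n+1}(x)=|S|^{-1}|\sum_{\la\in S}e(-\la x)|^2$, where the finite set $S\subset\Lambda$ is so nearly invariant that $1-\eps_{n+1}\le c_\la\le1$ for $\la\in\Lambda_{n+1}$.
\item Take $\eta_{n+1}$ so small that the closure of $U_{n+1}$ misses $Z_n$, and that $\hat f_n$ and $\hat g$ have norm at most $2^{-n}$ on $U_{n+1}$.
\end{itemize}
Now take $N$ so large that the loss is less than $\eps_n$, that $h_{n+1}\ge2(m_{n+1}+1)/\eps_{n+1}$, and that the estimates above hold with $W$ the closure of $U_{n+1}$.

\emph{The limit.} For $\la\in\Lambda_n$ we have $M_N(\la)=c_\la\sqrt N$. By \eqref{eig} and Lemma~\ref{basic},
\[
\|\iota_nu_{\la,n}-\iota_{n+1}u_{\la,n+1}\|=O(\sqrt{\eps_n}).
\]
So $\iota_nu_{\la,n}$ converges for every $\la\in\Lambda$. The limit is an eigenfunction with eigenvalue $\la$, since $h_n\to\infty$. Let $\mathcal H_\Lambda$ be the closed span of these eigenfunctions. By the choice of $\eps_{n+1}$, every component of $\iota_{n+1}b_n$ is within $O(2^{-n})$ of $\mathcal H_\Lambda$.

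By \eqref{rest}, for $k\ge2$ the transform of every component of $f_k$ other than $\phi_k$ has norm $O(2^{-k})$ on $U_k$. Also $\sqrt{\eps_k}\,\|f_k\|\le2^{-k}$. Follow a component introduced at time $n$, and call its later versions $r^{(k)}\in L^2(F_k)$, $k>n$. By \eqref{stable}, both $\iota_kr^{(k)}$ and $|\hat r^{(k)}|$ have increments of norm $O(2^{-k})$. Let $r^\infty$ and $\psi$ be their limits. The correlation argument of Lemma~\ref{riesz} applies to the convergent sequence $\iota_kr^{(k)}$ and gives $\sigma_{r^\infty}=\psi^2d\xi$.

Thus $\iota_n\phi_n$ is within $O(2^{-n})$ of $\mathcal H_\Lambda\oplus\mathcal H_{ac}$, where $\mathcal H_{ac}$ is the absolutely continuous subspace. It follows that this sum is all of $L^2(X)$. For the component $g_n$, estimate \eqref{stable} applies from time $n$ on, so $\|\psi-|\hat g|\|=O(2^{-n})$. As $\hat g$ has no zeros and $n$ is arbitrary, the type of $\mathcal H_{ac}$ is Lebesgue measure.
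\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $G=\Z$. If $\Lambda$ is infinite, it is dense, so $E$ is null or conull. The conull case is Lemma~\ref{dense}. In the null case take the ergodic rotation with eigenvalue group $\Lambda$. It has rank one by del Junco's theorem that ergodic transformations with discrete spectrum have rank one \cite{dJ}.

If $\Lambda$ has finite order $n$, then $E$ is, up to a null set, the preimage of a symmetric set $E'$ under $\xi\mapsto n\xi$. Take the transformation given by Lemma~\ref{trivial} for $E'$, and build the tower of constant height $n$ over it. This map has rank one. Its Koopman representation is induced from $n\Z$, so the discrete, absolutely continuous and singular continuous parts of its spectral type are the lifts of those of the base. Condition \eqref{full} passes from $(\Lambda,E)$ to $(\{0\},E')$. This settles $G=\Z$.

Let $G=\R$. The case $\Lambda=\{0\}$ is Lemma~\ref{trivial}. Otherwise rescale time so that $1\in\Lambda$. Then $\Lambda$ and, up to a null set, $E$ are lifts of a subgroup and a set in $\T$. These satisfy \eqref{sym}, and they satisfy \eqref{full} if the original pair does. Take the corresponding rank one transformation and its suspension with constant roof one. This is a rank one flow, and the three parts of its spectral type are again the lifts of those of the base.
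\end{proof}

In Corollary~\ref{class}, the implication (ii)$\Rightarrow$(i) follows from Lemma~\ref{riesz}, the implication (i)$\Rightarrow$(iii) is \eqref{sym} together with \eqref{full}, and (iii)$\Rightarrow$(ii) is Theorem~\ref{main}.

\end{document}
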